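\documentclass{amsart}

\usepackage{amssymb,amsmath}
\usepackage[all]{xy}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Zp}{\mathbb{Z}_{(p)}}
\newcommand{\Fp}{\mathbb{Z}/p\mathbb{Z}}
\newcommand{\up}{\underline{p}}
\newcommand{\anick}{T^{2n+1}(p^{r})}
\newcommand{\lra}{\longrightarrow}
\newcommand{\map}[1]{\stackrel{#1}{\longrightarrow}}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}

\title{Anick's fibration by induction on a Postnikov tower}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
At an odd prime $p$, the $p^{r}$-power map on $\Omega^{2}S^{2n+1}$ factors
through the connecting map of Anick's fibration
$S^{2n-1}\to\anick\to\Omega S^{2n+1}$. This implies the exponent theorem of
Cohen, Moore, and Neisendorfer. Earlier constructions of the fibration start
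either from their analysis of Moore spaces or from Gray's classifying space
for the fiber of the double suspension. We give a short construction which
needs neither. The fibration and the homotopy exponent of the fiber of the
double suspension are obtained together, one homotopy group at a time.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Fix an odd prime $p$ and work $p$-locally. Extending Selick's
theorem~\cite{S} on $S^{3}$, Cohen, Moore, and
Neisendorfer~\cite{CMN1,CMN2,N2} proved that $p^{n}$ kills the torsion in
$\pi_{*}(S^{2n+1})$. They did so by lifting the $p^{th}$-power map on
$\Omega^{2}S^{2n+1}$ through the double suspension
$E^{2}\colon S^{2n-1}\to\Omega^{2}S^{2n+1}$. For $p\geq 5$, Anick~\cite{A}
went on to realize such a lift as the connecting map of a spherical
fibration over $\Omega S^{2n+1}$.

Two shorter constructions of this fibration followed, valid at all odd
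primes. Both begin with Gray's~\cite{G2} fibration
\[S^{2n-1}\map{E^{2}}\Omega^{2}S^{2n+1}\map{\nu}BW_{n},\]
where $W_{n}$ is the fiber of $E^{2}$. Gray and Theriault~\cite{GT} extend
$\nu$ over a larger space by induction on cells. The obstructions are
multiples of $p$, and they vanish because $BW_{n}$ is a homotopy associative
$H$-space whose $p^{th}$-power map is null homotopic. That fact~\cite{T2} is
deduced from the theorem of Cohen, Moore, and Neisendorfer.
Theriault~\cite{T1} removed this dependence by making two successive
extensions, each with its own divisibility theorem. Besides $BW_{n}$, his
argument needs a multiplicative form of Selick's lift of the James--Hopf
invariant, the $H$-space exponent of the fiber of the degree $p$ map on
$S^{2np+1}$, and a factorization of the $p^{th}$-power map on
$\Omega^{2}S^{2np+1}$ (for which see also~\cite{R}).

Here we prove the main theorem of~\cite{T1} without any of these inputs.

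\begin{theorem}
\label{main}
For every odd prime $p$ and all $n,r\geq 1$ there exist a space $\anick$ and
a $p$-local homotopy fibration sequence
\[\Omega^{2}S^{2n+1}\map{\varphi_{r}}S^{2n-1}\lra\anick\lra\Omega S^{2n+1}\]
such that $E^{2}\circ\varphi_{r}$ is homotopic to the $p^{r}$-power map on
$\Omega^{2}S^{2n+1}$.
\end{theorem}

Taking $r=1$, we see that $p$ times a torsion class of $S^{2n+1}$ is the
double suspension of a torsion class of $S^{2n-1}$. Since $\pi_{*}(S^{1})$
has no torsion, the exponent theorem follows.

\begin{corollary}
\label{exp}
Every $p$-torsion element of $\pi_{*}(S^{2n+1})$ has order dividing
$p^{n}$.\qed
\end{corollary}

The idea is that the exponent of $W_{n}$ need not be known in advance. If $p$
kills the first few homotopy groups of $W_{n}$, then obstruction theory
produces an approximation to the fibration. The Serre spectral sequence of
that approximation shows that $p$ kills the next homotopy group, and the
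process repeats. Apart from general homotopy theory, we use only the James
construction, the mod-$p$ homology of $\Omega^{2}S^{2n+1}$, and the splitting
of a smash product of two Moore spaces. No Hopf invariant or loop space
decomposition is needed.

Several ingredients are borrowed. The spaces $F$ and $E$ below are those
of~\cite{CMN1,CMN2}, and our model for $F$ is a form of Gray's relative James
construction~\cite{G1}. The maps $y_{k}$ are hand-made versions of the
relative Samelson products in~\cite{CMN1}. Using them to extend a map over
$E$, by setting divisibility against an exponent, is the method
of~\cite{GT}, and Theorem~\ref{extension} is a variant of the extension
theorem there. The aim of proving Theorem~\ref{main} before
Corollary~\ref{exp} is from~\cite{T1}. What appears to be new is the
induction just described, and the use of classifying spaces of
self-equivalences in place of $BW_{n}$, which makes it possible.

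\section{An outline of the proof of Theorem~\ref{main}}
\label{sec:proof}

We state three propositions and deduce the theorem from them. Write
\[S=S^{2n-1},\qquad J=\Omega S^{2n+1},\qquad G=\Omega J=\Omega^{2}S^{2n+1},\]
and regard $E^{2}$ as the inclusion of a subcomplex $S\subset G$. Let $\up$
denote the degree $p$ map on a sphere, and let $P^{j}=S^{j-1}\cup_{\up}e^{j}$.
Unless stated otherwise, these spaces are localized at $p$ and homology has
coefficients in $\Zp$. Spaces are replaced by $CW$-complexes when necessary,
and $\Map(\ ,\ )$ denotes the space of unbased maps.

The first proposition factors the self-map $\Omega\up$ of $J$.

\begin{proposition}
\label{F}
There is a simply connected space $F$, the union of subcomplexes
$*=F_{0}\subset F_{1}\subset\cdots$, and there are maps
$J\map{\partial}F\map{\phi}J$, with the following properties.
\begin{enumerate}
\item[(a)] $\phi\circ\partial\simeq\Omega\up$.
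\item[(b)] Like $\widetilde{H}_{*}(J)$, the homology $\widetilde{H}_{*}(F)$
is $\Zp$ in each degree $2nk$, $k\geq 1$, and is zero otherwise. For suitable
generators, $\partial_{*}$ is multiplication by $p$ in each of these degrees.
\item[(c)] $F_{1}=S^{2n}$, and for $k\geq 2$ there is a homotopy pushout
\[\xymatrix{
S^{2nk-1}\ar[r]\ar[d] & F_{k-1}\ar[d] \\
P^{2nk}\ar[r]^-{y_{k}} & F_{k}}\]
in which the left map is the inclusion of the bottom cell and
$\phi\circ y_{k}$ is null homotopic.
\end{enumerate}
\end{proposition}

Next, for $2n<m<\infty$, take the Moore--Postnikov factorization
\[S\subset Y_{m}\map{\eta}G\]
of $E^{2}$. Up to homotopy, $Y_{m}$ is obtained from $S$ by attaching cells
of dimension at least~$m$, and $\eta$ is a fibration whose fiber $V_{m}$
satisfies
\begin{equation}
\label{V}
\pi_{j}(V_{m})\cong
\begin{cases}
\pi_{j+1}(G,S) & \text{if } j+1<m,\\
0 & \text{if } j+1\geq m.
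\end{cases}
\end{equation}
In particular, $\eta$ induces an isomorphism
$\pi_{m}(Y_{m},S)\cong\pi_{m}(G,S)$. We also allow $m=\infty$. In that case
$Y_{\infty}\simeq S$, the map $\eta$ is $E^{2}$ made into a fibration, and
$V_{\infty}=W_{n}$.

\begin{proposition}
\label{exptofib}
Let $2n<m\leq\infty$, and suppose that $p\cdot\pi_{j}(G,S)=0$ for all $j<m$.
Then there is a homotopy fibration sequence
\begin{equation}
\label{Rfib}
\Omega F\map{\delta}Y_{m}\lra R\lra F
\qquad\text{with}\qquad \eta\circ\delta\simeq\Omega\phi.
\end{equation}
\end{proposition}

\begin{proposition}
\label{fibtoexp}
Let $2n<m<\infty$. If there is a sequence as in~\eqref{Rfib}, then
$p\cdot\pi_{m}(G,S)=0$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{main}]
The groups $\pi_{j}(G,S)$ vanish for $j\leq 2n$ (Lemma~\ref{homology}). For
$m>2n$, Propositions~\ref{exptofib} and~\ref{fibtoexp} show that if $p$ kills
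$\pi_{j}(G,S)$ for all $j<m$, then it kills $\pi_{m}(G,S)$. Hence
$p\cdot\pi_{*}(G,S)=0$.

Proposition~\ref{exptofib} therefore applies with $m=\infty$. It gives a
homotopy fibration $S\to R\to F$ whose connecting map satisfies
$E^{2}\circ\delta\simeq\Omega\phi$. Define $\anick$ by the homotopy pullback
\[\xymatrix@C=4em{
\anick\ar[rr]\ar[d] & & R\ar[d] \\
J\ar[r]^-{\Omega\up^{r-1}} & J\ar[r]^-{\partial} & F.}\]
The left map has fiber $S$ and connecting map
$\varphi_{r}=\delta\circ\Omega\partial\circ\Omega^{2}\up^{r-1}$. By
Proposition~\ref{F}(a), $E^{2}\circ\varphi_{r}\simeq\Omega^{2}\up^{r}$. This
is the $p^{r}$-power map, because $S^{2n+1}$ is an $H$-space.
\end{proof}

Section~\ref{sec:background} collects the classical facts we need. The three
propositions are proved, in order, in Sections~\ref{sec:pdiv},
\ref{sec:extension} and~\ref{sec:exponent}. Section~\ref{sec:consequences}
records two by-products.

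\section{Background results}
\label{sec:background}

The mod-$p$ homology of $G$ is well known (see~\cite{C}):
\[H_{*}(G;\Fp)\cong\Lambda(a_{0},a_{1},\ldots)\otimes\Fp[b_{1},b_{2},\ldots].\]
Here $|a_{i}|=2np^{i}-1$, $|b_{i}|=2np^{i}-2$, the Bockstein satisfies
$\beta a_{i}=b_{i}$ for $i\geq 1$, and $a_{0}$ comes from $S$. The homology
with respect to $\beta$ is $\Lambda(a_{0})$, which gives part~(a) below. The
first class not coming from $S$ is $b_{1}$, which gives the classical fact
that $(G,S)$ is $(2np-3)$-connected. As $p\geq 3$, we have $2np-3\geq 4n-2$,
and part~(b) follows using~\eqref{V}.

\begin{lemma}
\label{homology}
{\rm (a)} $p\cdot H_{j}(G)=0$ for $j\geq 2n$.

{\rm (b)} The pair $(G,S)$ is $(4n-2)$-connected, and each $V_{m}$ is
$(4n-3)$-connected.\qed
\end{lemma}

By part~(b), the restriction of the loop multiplication to $S\times S$
compresses into $S$ relative to $S\vee S$. This is the usual proof that odd
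spheres are $H$-spaces at odd primes (compare~\cite{Ad}). Extending the
homotopy, we replace the loop multiplication by a homotopic multiplication
\[\mu\colon G\times G\lra G\]
which has a strict unit and satisfies $\mu(S\times S)\subset S$. Let
$\rho\colon(G,S)\to(G,S)$ be the $p^{th}$-power map of $\mu$, with any
bracketing. As for any pair of $H$-spaces, $\pi_{1}(S)$ acts trivially on
$\pi_{j}(G,S)$, and $\rho$ induces multiplication by $p$ on this group, for
$j\geq 2$. As a self-map of $G$, the map $\rho$ is homotopic to
$\Omega^{2}\up$.

We also need the classification of fibrations, in the following form. It
requires no finiteness hypothesis on the base or the fiber.

\begin{theorem}[see~\cite{DDK}]
\label{classification}
For any $CW$-complex $V$ there is a fibration with fiber $V$ over a space
$B\Aut(V)$ with the following properties. Every fibration $\eta$ with fiber
$V$ over a connected $CW$-complex $B$ is fiber homotopy equivalent to its
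pullback along a map $c\colon B\to B\Aut(V)$. Moreover,
\[\pi_{j+1}\bigl(\Map(B,B\Aut(V)),c\bigr)\cong\pi_{j}(\Aut(\eta))
\qquad\text{for } j\geq 0,\]
where $\Aut(\eta)$ is the space of fiber homotopy self-equivalences of $\eta$
over $B$.\qed
\end{theorem}

Finally, since $p$ is odd, there is a homotopy equivalence~\cite{N1}
\begin{equation}
\label{smash}
P^{i}\wedge P^{j}\simeq P^{i+j}\vee P^{i+j-1}\qquad (i,j\geq 2).
\end{equation}

\section{$p$-divisibility}
\label{sec:pdiv}

In this section we prove Proposition~\ref{F}. We work with unlocalized spaces
and localize at the end. Take for $J$ the James construction~\cite{J}, the
free monoid on $S^{2n}$ with the basepoint $*$ as unit, and let $J_{k}$
consist of the words of length at most $k$. Then $\Omega\up$ corresponds to
the homomorphism $J(\up)$ which applies $\up\colon S^{2n}\to S^{2n}$ to each
letter. Define
\[F=(S^{2n}\times J)/\!\sim\,,\qquad (*,aw)\sim(\up(a),w)
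\quad\text{for } a\in S^{2n},\ w\in J.\]
(This is a model for the fiber of the pinch map $P^{2n+1}\to S^{2n+1}$, but
we will not use that.) Write $[x,w]$ for the class of $(x,w)$, and for
$k\geq 1$ let $F_{k}$ be the image of $S^{2n}\times J_{k-1}$.

Each point of $F$ other than the basepoint has a unique representative
$(x,w)$ with $x\neq *$. So the map $(S^{2n})^{k}\to F_{k}$ given by
$(x,a_{2},\ldots,a_{k})\mapsto[x,a_{2}\cdots a_{k}]$ sends the fat wedge into
$F_{k-1}$ and the open top cell homeomorphically onto $F_{k}-F_{k-1}$. Thus
$F$ has one cell in each dimension $2nk$, with $F_{1}=S^{2n}$ and
$F_{k}/F_{k-1}=(S^{2n})^{\wedge k}$. Define
\[\partial(w)=[*,w],\qquad \phi[x,w]=x\,J(\up)(w).\]
The formula for $\phi$ respects the relation, and
$\phi\circ\partial=J(\up)$. The map $J_{k}/J_{k-1}\to F_{k}/F_{k-1}$ induced
by $\partial$ is $\up\wedge 1\wedge\cdots\wedge 1$, which has degree $p$.
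This proves parts~(a) and~(b).

For part~(c) we use the maps $F_{k}\times S^{2n}\to F_{k+1}$ given by
$[x,w]\cdot a=[x,wa]$. They identify $F_{k+1}/F_{k}$ with
$(F_{k}/F_{k-1})\wedge S^{2n}$, and they satisfy
\begin{equation}
\label{equivariance}
\phi(z\cdot a)=\phi(z)\,\up(a).
\end{equation}
Let $P=P^{2n}$ and let $q\colon P\to S^{2n}$ be the pinch map, so that
$\up\circ q$ is null homotopic. For a map $f$ into $F_{k}$, write
$\overline{f}$ for its composite with $F_{k}\to F_{k}/F_{k-1}$.

\begin{lemma}
\label{bracket}
Let $A$ be a suspension, let $k\geq 1$, and let $f\colon A\to F_{k}$ be a
based map. Then there is a map $f'\colon A\wedge P\to F_{k+1}$ such that
$\overline{f'}\simeq\overline{f}\wedge q$ and $\phi\circ f'$ is null
homotopic.
\end{lemma}

\begin{proof}
Put $A\rtimes P=(A\times P)/(*\times P)$, and let $\pi\colon A\rtimes P\to A$
be the projection. As $A$ is a suspension, $\pi$ and the quotient map to
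$A\wedge P$ add up to a homotopy equivalence
$A\rtimes P\to A\vee(A\wedge P)$. So the quotient map has a right homotopy
inverse $s$ with $\pi\circ s$ null homotopic.

Define $g\colon A\times P\to F_{k+1}$ by $g(a,b)=f(a)\cdot q(b)$. On
$*\times P$ this is the map $\up\circ q$ into $F_{1}=S^{2n}$. A null homotopy
of it within $F_{1}$ determines a map $g'\colon A\rtimes P\to F_{k+1}$. Let
$f'=g'\circ s$. The null homotopy is collapsed along with $F_{k}$, so
$\overline{f'}\simeq\overline{f}\wedge q$.

By~\eqref{equivariance}, $\phi g(a,b)=\phi f(a)\,\up q(b)$. Since
$\up\circ q$ is null homotopic, the maps $\phi\circ g'$ and
$\phi\circ f\circ\pi$ become homotopic when composed with
$A\times P\to A\rtimes P$. The homomorphism of groups
$[A\rtimes P,J]\to[A\times P,J]$ is injective, by the Puppe sequence, because
$*\times P$ is a retract of $A\times P$. Hence
$\phi\circ g'\simeq\phi\circ f\circ\pi$. It follows that
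$\phi\circ f'\simeq\phi\circ f\circ\pi\circ s$ is null homotopic.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{F}(c)]
Apply the lemma to the identity map $S^{2n}\to F_{1}$ to obtain
$y_{2}\colon P^{4n}=S^{2n}\wedge P\to F_{2}$. Given
$y_{k}\colon P^{2nk}\to F_{k}$, let $y_{k+1}$ be the restriction of $y_{k}'$
to the summand $P^{2n(k+1)}$ of $P^{2nk}\wedge P$ given by~\eqref{smash}.
Each $\phi\circ y_{k}$ is null homotopic, and by induction $y_{k}$ is an
isomorphism on $H_{2nk}(\ ;\Fp)$. Taking $y_{k}$ to be cellular gives the
square in~(c). The induced map $P^{2nk}/S^{2nk-1}\to F_{k}/F_{k-1}$ is a map
of $2nk$-spheres of degree prime to $p$. All four spaces in the square are
simply connected, so it is a homotopy pushout after localization.
\end{proof}

\section{An extension theorem}
\label{sec:extension}

Let $G\to E\to F$ be the principal fibration induced by $\phi\colon F\to J$.
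Its connecting map is $\Omega\phi$. In the next theorem $Z$ is not required
to be $p$-local or an $H$-space.

\begin{theorem}
\label{extension}
Let $c\colon G\to Z$ be a map, and let $N$ be its path component in
$\Map(G,Z)$. If $N$ is $(2n-1)$-connected and $p\cdot\pi_{*}(N)=0$, then $c$
extends over $E$ up to homotopy.
\end{theorem}

\begin{proof}
Let $C_{1}$ be the cone on $S^{2n-1}$, and let $C_{k}=P^{2nk}$ for $k\geq 2$.
By Proposition~\ref{F}(c), for every $k\geq 1$ the space $F_{k}$ is the
homotopy pushout of $F_{k-1}\leftarrow S^{2nk-1}\to C_{k}$, and $\phi$ is
null homotopic on $C_{k}$. So the fibration $E\to F$ is trivial over $C_{k}$.
Let $E_{k}$ be the part of $E$ over $F_{k}$. Pulling a fibration back over a
homotopy pushout gives a homotopy pushout~\cite{M}, so we obtain one of the
form
\[\xymatrix{
S^{2nk-1}\times G\ar[r]^-{\alpha}\ar[d] & E_{k-1}\ar[d] \\
C_{k}\times G\ar[r] & E_{k}.}\]
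The trivialization can be chosen so that $\alpha$ restricts on $*\times G$ to
the inclusion of the fiber.

Start with $c_{0}=c$ on $E_{0}=G$, and suppose that
$c_{k-1}\colon E_{k-1}\to Z$ extends $c$ up to homotopy. The adjoint of
$c_{k-1}\circ\alpha$ is a map $S^{2nk-1}\to N$. By hypothesis $N$ is simply
connected and $p$-local. If $k=1$, the adjoint is null homotopic by
connectivity. If $k\geq 2$, its homotopy class is killed by $p$. In either
case it extends over $C_{k}$. The pushout then gives
$c_{k}\colon E_{k}\to Z$ extending $c_{k-1}$ up to homotopy. These maps
assemble to a map on the telescope of the $E_{k}$, which is equivalent
to~$E$.
\end{proof}

We will apply this to the classifying map of $\eta\colon Y_{m}\to G$. Write
$Y=Y_{m}$ and $V=V_{m}$. By Lemma~\ref{homology}(b), the space $\Map(S,V)$ is
$(2n-2)$-connected, and in particular connected. The evaluation fibration
$\Map(S,V)\to V$ has a section, so
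\begin{equation}
\label{mapSV}
\pi_{j}(\Map(S,V))\cong\pi_{j}(V)\oplus\pi_{j+2n-1}(V).
\end{equation}

\begin{lemma}
\label{gauge}
The restriction of $\eta$ over $S\subset G$ is fiber homotopy trivial, and
$\Aut(\eta)$ is weakly equivalent to $\Map(S,V)$.
\end{lemma}

\begin{proof}
Suppose that $K$ is obtained from $L$ by attaching cells of dimension at
least $m$, and fix a map $K\to G$. Since $\pi_{j}(V)=0$ for $j\geq m-1$,
every lift through $\eta$ defined on $L$ extends over $K$, and the space of
extensions is weakly contractible. (For $m=\infty$, read this as the case in
which $L\subset K$ is a homotopy equivalence.)

Apply this first to the map $S\times Y\to G$ given by
$(s,y)\mapsto\mu(s,\eta(y))$. It has a lift on $(S\times S)\cup(*\times Y)$,
given by $\mu$ on the first piece and by the identity on the second. So it
has a lift $\theta\colon S\times Y\to Y$ extending this one. For $v\in V$ we
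have $\eta\theta(s,v)=s$ and $\theta(*,v)=v$. Thus $\theta$ restricts to a
map $S\times V\to\eta^{-1}(S)$ over $S$ which is the identity on one fiber.
Such a map is a fiber homotopy equivalence.

Now apply the same observation to $\eta\colon Y\to G$ and the pair $(Y,S)$.
It shows that the space of self-maps of $Y$ over $G$ is weakly equivalent to
the space of sections of $\eta$ over $S$, and hence to $\Map(S,V)$. This
space is connected, so every self-map of $Y$ over $G$ is fiber homotopic to
the identity and belongs to $\Aut(\eta)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{exptofib}]
Let $c\colon G\to B\Aut(V)$ classify $\eta$, and let $N$ be its component in
$\Map(G,B\Aut(V))$. By Theorem~\ref{classification} and Lemma~\ref{gauge},
\[\pi_{j+1}(N)\cong\pi_{j}(\Map(S,V)).\]
So $N$ is $(2n-1)$-connected. The hypothesis and~\eqref{V} give
$p\cdot\pi_{*}(V)=0$, so $p\cdot\pi_{*}(N)=0$ by~\eqref{mapSV}. By
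Theorem~\ref{extension}, $c$ extends over $E$.

The extension classifies a fibration $R\to E$ whose restriction over $G$ is
equivalent to $\eta$. The composite $R\to E\to F$ therefore has fiber $Y$,
and there is a map of homotopy fibration sequences
\[\xymatrix{
\Omega F\ar[r]^-{\delta}\ar@{=}[d] & Y\ar[r]\ar[d]^{\eta}
   & R\ar[r]\ar[d] & F\ar@{=}[d] \\
\Omega F\ar[r]^-{\Omega\phi} & G\ar[r] & E\ar[r] & F.}\]
The top row is~\eqref{Rfib}.
\end{proof}

\section{The next homotopy group}
\label{sec:exponent}

It remains to prove Proposition~\ref{fibtoexp}. Fix $2n<m<\infty$ and a
sequence~\eqref{Rfib}, and again write $Y=Y_{m}$ and $V=V_{m}$. Pulling
$R\to F$ back along $\partial$ gives a map of homotopy fibration sequences
\[\xymatrix{
G\ar[r]^-{\ell}\ar[d]_{\Omega\partial} & Y\ar[r]\ar@{=}[d]
   & X\ar[r]\ar[d]^{h} & J\ar[d]^{\partial} \\
\Omega F\ar[r]^-{\delta} & Y\ar[r] & R\ar[r] & F}\]
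which defines $X$, $h$ and $\ell$. Note that
$\eta\circ\ell\simeq\Omega(\phi\circ\partial)\simeq\rho$.

\begin{lemma}
\label{zero}
The map $\ell_{*}\colon H_{m}(G)\to H_{m}(Y)$ is zero.
\end{lemma}

\begin{proof}
The path fibration $PJ\to J$ maps to $X\to J$, and the map on fibers is
$\ell$. So $\ell_{*}$ factors as
\[H_{m}(G)\cong H_{m+1}(PJ,G)\lra H_{m+1}(X,Y)\map{h_{*}}H_{m+1}(R,Y)
\lra H_{m}(Y),\]
where the last map is the boundary map. Since $p\cdot H_{m}(G)=0$ by
Lemma~\ref{homology}(a), it suffices to show that $h_{*}$ is $p$ times a
homomorphism.

The Serre spectral sequences for $H_{*}(X,Y)$ and $H_{*}(R,Y)$ have second
page $\widetilde{H}_{s}(B)\otimes H_{t}(Y)$, with $B=J$ and $B=F$
respectively. This vanishes for $s<2n$. So the nonzero terms of total degree
at most $m+1$ have $t<m$, as do the sources of all differentials into them.
For $t<m$ we have $H_{t}(Y)\cong H_{t}(S)$, so only the rows $t=0$ and
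$t=2n-1$ are involved. These rows lie in total degrees $2nk$ and $2nk-1$
respectively. As $m>2n$, the source and target of $h_{*}$ vanish unless $m+1$
equals $2nk$ or $2nk-1$ for some $k\geq 2$. In those two cases they are,
naturally, the kernel and the cokernel respectively of
\[d^{2n}\colon H_{2nk}(B)\lra H_{2n(k-1)}(B)\otimes H_{2n-1}(Y).\]

Use the generators of Proposition~\ref{F}(b) to identify both sides with
$\Zp$. Then $d^{2n}$ is multiplication by a number $e_{B}$, and the map of
spectral sequences is multiplication by $p$ on both sides. Naturality gives
$pe_{J}=e_{F}\,p$, so $e_{J}=e_{F}$. This identifies $H_{m+1}(X,Y)$ with
$H_{m+1}(R,Y)$ in such a way that $h_{*}$ is multiplication by $p$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{fibtoexp}]
By homotopy lifting we may assume that $\eta\circ\ell=\rho$. The restriction
$\rho|_{S}\colon S\to G$ then has two lifts to $Y$, namely $\ell|_{S}$ and
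the composite $S\map{\rho}S\subset Y$. Since $\rho(S)\subset S$ and $\eta$ is
trivial over $S$ by Lemma~\ref{gauge}, the space of all lifts of $\rho|_{S}$
is equivalent to $\Map(S,V)$, which is connected. So we may deform $\ell$,
through lifts of $\rho$, until these two lifts agree. Then $\rho$ factors as
a composite of maps of pairs
\[(G,S)\map{\ell}(Y,S)\map{\eta}(G,S).\]
Consider the commutative diagram
\[\xymatrix{
\pi_{m}(G,S)\ar[r]^-{\ell_{*}}\ar[d]
   & \pi_{m}(Y,S)\ar[r]^-{\eta_{*}}_-{\cong}\ar[d] & \pi_{m}(G,S) \\
H_{m}(G,S)\ar[r]^-{\ell_{*}} & H_{m}(Y,S) & }\]
in which the vertical maps are Hurewicz homomorphisms. The bottom map is zero
by Lemma~\ref{zero}, because $H_{m}(G)\to H_{m}(G,S)$ is onto for $m>2n$. The
pair $(Y,S)$ is $(m-1)$-connected, and $\pi_{1}(S)$ acts trivially on
$\pi_{m}(Y,S)\cong\pi_{m}(G,S)$. So the second vertical map is an
isomorphism, for $n=1$ as well as for $n>1$. The composite along the top row
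is therefore zero. But this composite is $\rho_{*}$, which is multiplication
by $p$.
\end{proof}

This completes the proof of Theorem~\ref{main}.

\section{Consequences}
\label{sec:consequences}

Two further results of Cohen, Moore, and Neisendorfer~\cite{CMN1,CMN2,N2} can
be read off from the proof. The first is what the induction established,
since $\pi_{j}(W_{n})\cong\pi_{j+1}(G,S)$.

\begin{corollary}
$p\cdot\pi_{*}(W_{n})=0$.\qed
\end{corollary}

The second concerns the fibration $S^{2n-1}\to R\to F$ obtained for
$m=\infty$.

\begin{corollary}
There is a homotopy equivalence $\Omega F\simeq S^{2n-1}\times\Omega R$.
\end{corollary}

\begin{proof}
On $F_{1}=S^{2n}$ the map $\phi$ is the inclusion of the bottom cell of $J$.
So $\Omega\phi$ is an isomorphism on $\pi_{2n-1}$. The same is true of
$E^{2}$, and hence of $\delta\colon\Omega F\to S^{2n-1}$. Thus $\delta$ has a
right homotopy inverse, and multiplying it with $\Omega R\to\Omega F$ gives
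the equivalence.
\end{proof}

Our construction does not address the $H$-space structure on $\anick$, which
is not part of Theorem~\ref{main}. For that, see~\cite{GT}.

\begin{thebibliography}{CMN2}

\bibitem[Ad]{Ad} J.~F. Adams, \emph{The sphere, considered as an $H$-space
mod $p$}, Quart. J. Math. Oxford \textbf{12} (1961), 52--60.

\bibitem[An]{A} D.~Anick, \emph{Differential algebras in topology}, Research
Notes in Mathematics \textbf{3}, A~K Peters, 1993.

\bibitem[C]{C} F.~R. Cohen, \emph{The homology of $\mathcal{C}_{n+1}$-spaces,
$n\geq 0$}, in: F.~R. Cohen, T.~J. Lada and J.~P. May, The homology of
iterated loop spaces, Lecture Notes in Math. \textbf{533}, Springer, 1976.

\bibitem[CMN1]{CMN1} F.~R. Cohen, J.~C. Moore and J.~A. Neisendorfer,
\emph{Torsion in homotopy groups}, Ann. of Math. \textbf{109} (1979),
121--168.

\bibitem[CMN2]{CMN2} F.~R. Cohen, J.~C. Moore and J.~A. Neisendorfer,
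\emph{The double suspension and exponents of the homotopy groups of spheres},
Ann. of Math. \textbf{110} (1979), 549--565.

\bibitem[DDK]{DDK} E.~Dror, W.~G. Dwyer and D.~M. Kan, \emph{Automorphisms of
fibrations}, Proc. Amer. Math. Soc. \textbf{80} (1980), 491--494.

\bibitem[G1]{G1} B.~Gray, \emph{On the homotopy groups of mapping cones},
Proc. London Math. Soc. \textbf{26} (1973), 497--520.

\bibitem[G2]{G2} B.~Gray, \emph{On the iterated suspension}, Topology
\textbf{27} (1988), 301--310.

\bibitem[GT]{GT} B.~Gray and S.~Theriault, \emph{An elementary construction
of Anick's fibration}, Geom. Topol. \textbf{14} (2010), 243--275.

\bibitem[J]{J} I.~M. James, \emph{Reduced product spaces}, Ann. of Math.
\textbf{62} (1955), 170--197.

\bibitem[M]{M} M.~Mather, \emph{Pull-backs in homotopy theory}, Canad. J.
Math. \textbf{28} (1976), 225--263.

\bibitem[N1]{N1} J.~A. Neisendorfer, \emph{Primary homotopy theory}, Mem.
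Amer. Math. Soc. \textbf{25} (1980), no.~232.

\bibitem[N2]{N2} J.~A. Neisendorfer, \emph{$3$-primary exponents}, Math.
Proc. Cambridge Philos. Soc. \textbf{90} (1981), 63--83.

\bibitem[R]{R} W.~Richter, \emph{A conjecture of Gray and the $p$-th power
map on $\Omega^{2}S^{2np+1}$}, Proc. Amer. Math. Soc. \textbf{142} (2014),
2151--2160.

\bibitem[S]{S} P.~Selick, \emph{Odd primary torsion in $\pi_{k}(S^{3})$},
Topology \textbf{17} (1978), 407--412.

\bibitem[T1]{T1} S.~D. Theriault, \emph{Anick's fibration and the odd primary
homotopy exponent of spheres}, arXiv:0803.3205.

\bibitem[T2]{T2} S.~D. Theriault, \emph{The $3$-primary classifying space of
the fiber of the double suspension}, Proc. Amer. Math. Soc. \textbf{136}
(2008), 1489--1499.

\end{thebibliography}

\end{document}
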